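\documentclass[10pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{nota}[thm]{Notation}
\numberwithin{equation}{section}

\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbA}{\mathbb{A}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbN}{\mathbb{N}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\calY}{\mathcal{Y}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\NA}{\mathrm{NA}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\DF}{DF}

\title{K-stability of Fano hypersurfaces in characteristic $p$}
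\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A smooth complex Fano hypersurface of dimension $n$, degree at least $3$ and index $r$ is K-stable when $r\leq 2$ or $n\geq r^3$, by theorems of Fujita and Abban--Zhuang. Their proofs use tools specific to characteristic $0$.

We bound from below the stability threshold of every smooth hypersurface over an algebraically closed field of characteristic $p>0$, with no condition on $p$. The Frobenius trace turns the problem into one about forms of degree one less than the degree of the hypersurface, and we control the base locus of these forms by counting points. It follows that every smooth Fano hypersurface of degree $d$ and index $r\leq \frac n2-\log d$ is uniformly K-stable. So is every smooth Fano hypersurface with $r\geq 3$ and $n\geq 3r$.
\end{abstract}

\maketitle

\section{Introduction and definitions}
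The stability threshold of a Fano variety\footnote{Unless stated otherwise, varieties are defined over an algebraically closed field $k$ of characteristic $p>0$.} is an invariant due to Fujita and Odaka \cite{FO}, which compares log discrepancies with average orders of vanishing. We use its valuative form, due to Blum and Jonsson \cite{BJ}, which needs no resolution of singularities.

\begin{dfn}
Let $X$ be a smooth projective variety of dimension $n$. A \emph{prime divisor over $X$} is a prime divisor $E$ on a normal projective variety $Y$ with a birational morphism $\sigma\colon Y\to X$. Its \emph{centre} is $\sigma(E)$ and its \emph{log discrepancy} is
$$A(E)=1+\ord_E(K_{Y/X}).$$
\end{dfn}
If $g$ is a section of a line bundle on $X$, we compute $\ord_E(g)$ in any trivialisation at the generic point of the centre.

\begin{dfn}\label{dfn:delta}
Let $L$ be an ample line bundle on $X$. For $\lambda\geq 0$ put
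$$\vol_L(E,\lambda)=\limsup_{m\to\infty}\frac{\dim\{g\in H^0(X,mL) : \ord_E(g)\geq \lambda m\}}{m^n/n!}.$$
The \emph{expected vanishing order} of $L$ along $E$ and the \emph{stability threshold} of $(X,L)$ are
$$S_L(E)=\frac{1}{L^n}\int_0^\infty\vol_L(E,\lambda)\,d\lambda,\qquad \delta(X,L)=\inf_E\frac{A(E)}{S_L(E)},$$
where $E$ runs over all prime divisors over $X$. When $X$ is Fano we write $\delta(X)=\delta(X,-K_X)$.
\end{dfn}
The function $\vol_L(E,\cdot)$ is non-increasing and has bounded support, and $S_{rL}=rS_L$ for every positive integer $r$.

For test configurations we follow Boucksom, Hisamoto and Jonsson \cite{BHJ}, whose formalism is set up in arbitrary characteristic. A normal ample test configuration $(\calX,\calL)$ has a Donaldson--Futaki invariant $\DF(\calX,\calL)$ and a norm $J^{\NA}(\calX,\calL)\geq 0$. The norm vanishes only if the test configuration is trivial.

\begin{dfn}
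A smooth Fano variety $X$ is \emph{K-stable} if $\DF>0$ on every non-trivial normal ample test configuration of $(X,-K_X)$. It is \emph{uniformly K-stable} if there is $\varepsilon>0$ such that $\DF\geq\varepsilon J^{\NA}$ on all of them.
\end{dfn}

A smooth hypersurface $X\subset\bbP^{n+1}$ of degree $d$ has $-K_X\sim rH$, where $H$ is a hyperplane section and $r=n+2-d$. It is Fano when $r\geq 1$, and $r$ is then its \emph{index}. The following well-known conjecture is usually posed over the complex numbers (see \cite[Problem 6]{XZ}), but it makes sense in every characteristic.

\begin{conj}\label{conj:hyp}
Every smooth Fano hypersurface of degree $d\geq 3$ is K-stable.
\end{conj}

The results closest to ours are the following ones in characteristic $0$.

\begin{thm}[{\cite{Fujita}, \cite{AZ1}, \cite{AZ2}}]\label{thm:AZ}
Let $X$ be a smooth complex Fano hypersurface of dimension $n$, degree $d\geq3$ and index $r$. If $r\leq 2$, or if $r\geq 3$ and $n\geq r^3$, then $X$ is K-stable.
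\end{thm}

Smooth complex cubic threefolds and fourfolds are K-stable by \cite{LiuXu} and \cite{Liu}. For more recent work over the complex numbers see \cite{CDG} and \cite{KLiuHXu}.

Much less is available in characteristic $p$. The $\alpha$-invariant criterion of Odaka and Sano \cite{OS} asks for $\alpha(X)>\frac{n}{n+1}$. It never applies when $r\geq 2$, because a hyperplane section gives $\alpha(X)\leq\frac1r$. Hattori and Odaka \cite{HO} have introduced a Frobenius analogue of the stability threshold. We know of no earlier result which proves Conjecture \ref{conj:hyp} in a prescribed positive characteristic for any index $r\geq2$.

We prove the following estimate.

\begin{thm}[Main Theorem]\label{thm:main}
Let $X\subset\bbP^{n+1}$ be a smooth hypersurface of dimension $n\geq 2$ and degree $d\geq 2$ over an algebraically closed field of characteristic $p>0$. Put $c=\lceil n/2\rceil$. Then
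$$\delta(X,H)\geq\frac{(n+1)\,c}{c+(d-1)\,d^{1/c}}.$$
\end{thm}

The inequality $\delta(X)>1$ implies uniform K-stability in any characteristic (Proposition \ref{prop:criterion}). This gives:

\begin{cor}\label{cor:stable}
Let $X$ be as in Theorem \ref{thm:main}, and suppose that $X$ is Fano of index $r$. If
\begin{equation}\label{eq:range}
d\,r^c<c^c,
\end{equation}
then $X$ is uniformly K-stable. In particular, $X$ is uniformly K-stable in each of the following cases:
\begin{itemize}
\item[(i)] $r\leq \frac n2-\log d$, where $\log$ is the natural logarithm;
\item[(ii)] $r\geq 3$ and $n\geq 3r$;
\item[(iii)] $r=2$ and $n\geq 7$, or $r=1$ and $n\geq 5$.
\end{itemize}
\end{cor}

Thus Conjecture \ref{conj:hyp} holds in every positive characteristic, for each index $r$, from a dimension that is linear in $r$. The corresponding bound in Theorem \ref{thm:AZ} is cubic. We make no generality assumption on $X$. The prime $p$ may be $2$ or may divide $d$, the Gauss map of $X$ may be inseparable, and $X$ need not be Frobenius split.

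We do not prove the whole of Conjecture \ref{conj:hyp}. Condition \eqref{eq:range} forces $r<n/2$, and it also leaves out some small dimensions in index $1$ and $2$.

\subsection{Organisation of the article and method of proof}
Section \ref{sec:tools} collects the facts we need on the Frobenius trace, volumes and point counts. Theorem \ref{thm:main} is proved in section \ref{sec:main} and Corollary \ref{cor:stable} in section \ref{sec:fano}.

Abban and Zhuang estimate $\delta$ by restricting to flags of subvarieties of $X$. For higher index they also use the Noether--Lefschetz theorem and consequences of Nadel vanishing, which are not at our disposal. We keep their idea of choosing a basis compatible with two filtrations at once \cite{AZ1}, but we apply it on the ambient projective space.

Fix a prime divisor $E$ over $X$, and let $W$ be the space of forms $h$ of degree $d-1$ such that
$$\ord_E(h|_X)\geq (n+1)S_H(E)-A(E).$$
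The central step, carried out in subsection \ref{sec:aux}, is to show that $W$ has no base point in $\bbP^{n+1}\setminus X$. The required members of $W$ are obtained as Frobenius traces of forms of very large degree. In subsection \ref{sec:low} we show that the base locus of any such linear system has dimension at most $n/2$. B\'ezout's theorem then bounds $\min_{h\in W}\ord_E(h|_X)$ by a multiple of $A(E)$, and the Main Theorem follows in subsection \ref{sec:proof}.

\section{Basic tools}\label{sec:tools}
\subsection{The Frobenius trace and log discrepancies}
In this subsection $X$ is a smooth projective variety of dimension $n$ and $E$ is a prime divisor over $X$.

\begin{nota}\label{nota:trace}
Let $q$ be a power of $p$. Let $K$ be a finitely generated extension of $k$ with a separating transcendence basis $y=(y_1,\dots,y_m)$, and write $dy=dy_1\wedge\dots\wedge dy_m$. Every $g\in K$ has a unique expression
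\begin{equation}\label{eq:pbasis}
g=\sum_{0\leq\alpha_i\leq q-1}g_\alpha^q\,y^\alpha,\qquad g_\alpha\in K.
\end{equation}
We put $\Tr_y(g)=g_{(q-1,\dots,q-1)}$, leaving $q$ out of the notation. This map is additive and satisfies $\Tr_y(a^qg)=a\Tr_y(g)$.
\end{nota}

Suppose that $y$ is a regular system of parameters at a smooth closed point of a variety with function field $K$. The local ring at that point is free over its subring of $q$-th powers, with basis the monomials in \eqref{eq:pbasis}. Hence $\Tr_y$ preserves this local ring and all its localisations.

The map $g\,dy\mapsto\Tr_y(g)\,dy$ is an iterate of the Cartier operator, and does not depend on $y$ (see \cite[\S1.3]{BK}). Explicitly, if $y'$ is another separating transcendence basis and $dy=\Delta\,dy'$, then
\begin{equation}\label{eq:cartier}
\Delta\cdot\Tr_y(g)=\Tr_{y'}(\Delta g).
\end{equation}

The next lemma is the computation behind the theorem of Hara and Watanabe that F-pure pairs are log canonical \cite{HW}.

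\begin{lem}\label{lem:trace}
Let $\xi$ be the generic point of the centre of $E$. Let $y_1,\dots,y_n\in\calO_{X,\xi}$ be such that $dy$ generates $\omega_X$ at $\xi$. Then for all $g\in k(X)$
$$\ord_E\Tr_y(g)\geq\frac{\ord_E(g)}{q}-A(E).$$
\end{lem}
\begin{proof}
Let $E\subset Y$. Choose a closed point of $E$ at which $Y$ and $E$ are smooth, and a regular system of parameters $y'$ of $Y$ there with $E=\{y_1'=0\}$. Write $dy=\Delta\,dy'$, so that $\ord_E\Delta=A(E)-1$. The map $\Tr_{y'}$ preserves $\calO_{Y,E}$, and $\Tr_{y'}((y_1')^{qj}b)=(y'_1)^j\Tr_{y'}(b)$ for all integers $j$. Therefore, for $b\neq0$,
$$\ord_E\Tr_{y'}(b)\geq\Big\lfloor\frac{\ord_E(b)}q\Big\rfloor\geq\frac{\ord_E(b)+1}{q}-1.$$
Taking $b=\Delta g$ and using \eqref{eq:cartier}, we get
$$\ord_E\Tr_y(g)+A(E)-1\geq\frac{\ord_E(g)+A(E)}{q}-1.$$
Since $A(E)>0$, the lemma follows.
\end{proof}

We also need the inequality of de Fernex, Ein and Musta\c{t}\u{a} between multiplicities and thresholds \cite{dFEM}, whose version in characteristic $p$ is due to Takagi and Watanabe \cite{TW}. We recall their argument in the form in which we use it.

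\begin{lem}\label{lem:length}
Let $x$ be a closed point of the centre of $E$ and let $y_1,\dots,y_n$ be a regular system of parameters at $x$. Let $1\leq c\leq n$ and let $h_1,\dots,h_c\in\calO_{X,x}$ vanish at $x$. Suppose that
$$\ell=\dim_k\calO_{X,x}/(h_1,\dots,h_c,y_{c+1},\dots,y_n)$$
is finite. Then
$$\min_i\ord_E(h_i)\leq\frac{\ell^{1/c}}{c}A(E).$$
\end{lem}
\begin{proof}
Let $B=\calO_{X,x}/(y_{c+1},\dots,y_n)$ and $\mathfrak q=(h_1,\dots,h_c)B$. The $h_i$ form a regular sequence in $B$, so
\begin{equation}\label{eq:colength}
\dim_kB/\mathfrak q^j=\ell\binom{j+c-1}{c}.
\end{equation}
Order $\bbN^c$ first by total degree and then lexicographically. For $0\neq g\in B$, let $\nu(g)$ be the least exponent in the expansion of $g$ in $k[[y_1,\dots,y_c]]$. Then $\nu(gg')=\nu(g)+\nu(g')$. The set
$$C=\{\nu(g)/j : j\geq1,\ 0\neq g\in\mathfrak q^j\}\subset\bbR^c$$
is closed under taking midpoints: if $g\in\mathfrak q^j$ and $g'\in\mathfrak q^{j'}$, consider $g^{j'}(g')^j\in\mathfrak q^{2jj'}$. So the closure of $C$ is convex.

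Fix $\gamma>\ell^{1/c}/c$. We claim that $C$ meets the open convex set $\{\alpha\in\bbR^c:\alpha_i<\gamma\text{ for all }i\}$. If it does not, a separating hyperplane gives $a_1,\dots,a_c\geq0$ with $\sum a_i=1$ and $\sum a_i\alpha_i\geq\gamma$ on $C$. The monomials $y^\alpha$ with $\sum a_i\alpha_i<\gamma j$ are then linearly independent modulo $\mathfrak q^j$. There are finitely many of them, so all $a_i>0$. Their number is at least the volume of the corresponding simplex. By the inequality of arithmetic and geometric means,
$$\dim_kB/\mathfrak q^j\geq\frac{(\gamma j)^c}{c!\,a_1\cdots a_c}\geq\frac{(c\gamma j)^c}{c!}.$$
For large $j$ this contradicts \eqref{eq:colength}, and the claim follows.

Hence there are $j\geq 1$ and $g\in(h_1,\dots,h_c)^j\subset\calO_{X,x}$ whose image in $B$ has least exponent $\alpha$ with all $\alpha_i<\gamma j$. Let $q$ be a large power of $p$ and put $b=\lfloor(q-1)/(\gamma j)\rfloor$. The expansion of $g^b$ contains the monomial $y^{b\alpha}$, which divides $(y_1\cdots y_n)^{q-1}$. So for some monomial $y^\beta$, the expansion of $y^\beta g^b$ contains $(y_1\cdots y_n)^{q-1}$. This says that $\Tr_y(y^\beta g^b)$ is a unit of $\calO_{X,x}$. Lemma \ref{lem:trace} gives
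$$0\geq\frac{bj}{q}\min_i\ord_E(h_i)-A(E).$$
Now let $q\to\infty$ and then $\gamma\to\ell^{1/c}/c$.
\end{proof}

\subsection{Volumes and point counts}
We quote two theorems. The first is Fujita approximation for graded linear series.

\begin{thm}[{\cite[Theorem 3.5]{LM}}]\label{thm:fujita}
Let $L$ be a line bundle on a projective variety $X$ of dimension $n$, and let $\bigoplus V_m\subset\bigoplus H^0(X,mL)$ be a graded subalgebra. Suppose that for all large $m$ the space $V_m$ is non-zero and defines a map that is birational onto its image. Then for each $\varepsilon>0$ there is $m_0\geq1$ such that
$$\lim_{j\to\infty}\frac{\dim (V_{m_0})^j}{(jm_0)^n/n!}\geq\limsup_{m\to\infty}\frac{\dim V_m}{m^n/n!}-\varepsilon,$$
where $(V_{m_0})^j\subset V_{jm_0}$ is spanned by the products of $j$ elements of $V_{m_0}$.
\end{thm}
In \cite{LM} the ground field is uncountable and of arbitrary characteristic. Extending $k$ changes none of the dimensions in the statement, so it holds over $k$.

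The second is the estimate of Deligne and Hooley--Katz \cite{Hooley}, with the uniform constant obtained by Ghorpade and Lachaud.

\begin{thm}[\cite{GL}]\label{thm:count}
Let $Y\subset\bbP^{m+1}$ be a hypersurface of degree $d$ and dimension $m\geq 2$ over $\bbF_q$. Suppose that its singular locus has dimension at most $s\in\{-1,0\}$, where $s=-1$ means that $Y$ is smooth. Then
$$\big|\,|Y(\bbF_q)|-|\bbP^m(\bbF_q)|\,\big|\leq C\,q^{(m+s+1)/2},$$
where $C$ depends only on $m$ and $d$.
\end{thm}

\section{Smooth hypersurfaces}\label{sec:main}
Throughout this section $X=\{f=0\}\subset\bbP^{n+1}$ is a smooth hypersurface of dimension $n\geq2$ and degree $d\geq2$. We write $P=k[x_0,\dots,x_{n+1}]$ and $R=P/(f)$, with graded pieces $P_m$ and $R_m=H^0(X,mH)$.

\subsection{Linear systems of low degree}\label{sec:low}
If $f=\sum_{i=1}^l g_ih_i$ with all factors of positive degree, then $X$ is singular where all the $g_i$ and $h_i$ vanish, so $2l\geq n+2$. We need a version of this classical remark in which $f$ only lies in the radical of $(h_1,\dots,h_l)$ and $l$ is arbitrary.

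\begin{prop}\label{prop:base}
Let $W\subset P_{d-1}$ be a linear subspace whose base locus $Z\subset\bbP^{n+1}$ is contained in $X$ as a set. Then $\dim Z\leq n/2$.
\end{prop}
\begin{proof}
We may assume that $Z\neq\emptyset$. Let $h_1,\dots,h_l$ span $W$. By the Nullstellensatz there is an identity $f^a=\sum g_ih_i$. Choose a finitely generated subring of $k$ that contains the coefficients of $f$, the $g_i$ and the $h_i$, and over which $X$ is smooth. Reduce modulo a maximal ideal. The identity survives, and the dimension of the projective scheme $Z$ does not drop. So we may assume that $f$ and $W$ are defined over a finite field $\bbF_q$, and that the geometric irreducible components of $Z$ are defined over $\bbF_q$. We let $q$ grow through the finite extensions of this field.

For $h\in W(\bbF_q)$ put
$$N(h)=|\{x\in\bbF_q^{n+2}: f(x)=h(x)\}|.$$
Consider the hypersurface $Y_h=\{f=x_{n+2}h\}\subset\bbP^{n+2}$. Its section by the hyperplane $x_{n+2}=0$ is the smooth variety $X$. So the singular locus of $Y_h$ misses a hyperplane, and is therefore finite. By Theorem \ref{thm:count},
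\begin{equation}\label{eq:N}
N(h)=|Y_h(\bbF_q)|-|X(\bbF_q)|=q^{n+1}+O(q^{(n+2)/2}),
\end{equation}
with an implied constant depending only on $n$ and $d$.

Now we average over $h$. Let $\widehat Z\subset\bbA^{n+2}$ be the cone over $Z$ and let $x\in\bbF_q^{n+2}$. If $x\notin\widehat Z$, evaluation at $x$ is a non-zero linear form on $W(\bbF_q)$, so a proportion $1/q$ of the forms $h$ satisfy $h(x)=f(x)$. If $x\in\widehat Z$, then $f(x)=0$ and all of them do. Hence
$$\frac1{|W(\bbF_q)|}\sum_{h\in W(\bbF_q)}N(h)=q^{n+1}+\Big(1-\frac1q\Big)|\widehat Z(\bbF_q)|.$$
Comparing with \eqref{eq:N} gives $|\widehat Z(\bbF_q)|=O(q^{(n+2)/2})$. By the Lang--Weil estimate, $\dim Z+1=\dim\widehat Z\leq(n+2)/2$.
\end{proof}

The bound is attained when $n=2m$, the hypersurface $X$ contains the linear space $x_0=\dots=x_m=0$, and $W$ is spanned by $x_0^{d-1},\dots,x_m^{d-1}$. This is why our method stops at index $n/2$.

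\begin{cor}\label{cor:order}
Let $W$ be as in Proposition \ref{prop:base}, let $E$ be a prime divisor over $X$, and put $c=\lceil n/2\rceil$. Then some $h\in W$ satisfies
$$\ord_E(h|_X)\leq\frac{(d-1)\,d^{1/c}}{c}A(E).$$
\end{cor}
\begin{proof}
Let $x$ be a closed point of the centre of $E$. If $x\notin Z$, then some $h\in W$ has order $0$ along $E$. Suppose that $x\in Z$.

Let $\Lambda$ be the intersection of $n-c$ general hyperplanes through $x$. Then $X\cap\Lambda$ has pure dimension $c$. The local equations of these hyperplanes are part of a regular system of parameters of $X$ at $x$. Since $\dim Z\leq n-c$ by Proposition \ref{prop:base}, the set $Z\cap\Lambda$ is finite.

The system $W$ has no base point on $(X\cap\Lambda)\setminus Z$. So for general $h_1,\dots,h_c\in W$ the scheme $X\cap\Lambda\cap\{h_1=\dots=h_c=0\}$ is finite. By B\'ezout's theorem its length at $x$ is at most $d(d-1)^c$. The result follows from Lemma \ref{lem:length}.
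\end{proof}

\subsection{Auxiliary forms}\label{sec:aux}
Fix a prime divisor $E$ over $X$ and write $A=A(E)$ and $S=S_H(E)$. The goal of this subsection is the following statement.

\begin{prop}\label{prop:forms}
For every closed point $u\in\bbP^{n+1}\setminus X$ there is $h\in P_{d-1}$ such that
$$h(u)\neq0\qquad\text{and}\qquad\ord_E(h|_X)\geq(n+1)S-A.$$
\end{prop}

We first extend $\ord_E$ to the ambient space, giving $f$ a large weight $t$. The parameter $t$ will cancel at the end.

\begin{nota}\label{nota:w}
Choose coordinates so that $u=(1:0:\dots:0)$. Order monomials lexicographically, with $x_0>x_1>\dots>x_{n+1}$. Since $f(u)\neq0$, the leading monomial of $f$ is $x_0^d$.

Let $\xi$ be the generic point of the centre of $E$ and let $\calO=\calO_{X,\xi}$. Choose a coordinate $x_{i_0}$ that does not vanish at $\xi$. For $g\in P_m$ write $g^\circ=g/x_{i_0}^m$. Let $z_1,\dots,z_{n+1}$ be the affine coordinates $x_j/x_{i_0}$ with $j\neq i_0$. As $X$ is smooth, we can number them so that
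$$\Delta=\partial f^\circ/\partial z_{n+1}$$
does not vanish at $\xi$. A bar denotes restriction to $X$. Note that $d\bar z_1\wedge\dots\wedge d\bar z_n$ generates $\omega_X$ at $\xi$.

By Hensel's lemma there is $\zeta\in\calO[[s]]$ with constant term $\bar z_{n+1}$ and $f^\circ(\bar z_1,\dots,\bar z_n,\zeta)=s$. Define a homomorphism of $k$-algebras
$$\iota\colon k[z_1,\dots,z_{n+1}]\to\calO[[s]],\qquad z_j\mapsto\bar z_j\ (j\leq n),\qquad z_{n+1}\mapsto\zeta.$$
Then $\iota(f^\circ)=s$, and $\iota$ reduces modulo $s$ to restriction to $X$. It follows that $\iota$ is injective, so it extends to an embedding $k(z_1,\dots,z_{n+1})\to k(X)((s))$.

For an integer $t\geq1$, define $w_t$ on $\calO[[s]]$ by
$$w_t\Big(\sum a_is^i\Big)=\min_i\{\ord_E(a_i)+it\},$$
and for a form $g$ put $w_t(g)=w_t(\iota(g^\circ))$.
\end{nota}

On non-zero elements $w_t$ takes values in $\bbN$, and it is non-decreasing in $t$. It satisfies $w_t(ab)\geq w_t(a)+w_t(b)$ and $w_t(a+b)\geq\min\{w_t(a),w_t(b)\}$. Moreover,
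\begin{equation}\label{eq:w}
w_t(f)=t,\qquad w_t(g)\geq\min\{\ord_E(g|_X),\,t\}\quad\text{for every form }g.
\end{equation}

For real $\mu$, consider the subspace
$$F_t^\mu R_m=\{g|_X: g\in P_m,\ w_t(g)\geq\mu\}\subset R_m.$$
The total weight of this filtration is
$$\sigma_t(m)=\sum_{j\geq1}\dim F^j_tR_m=m\int_0^\infty\dim F_t^{\lambda m}R_m\,d\lambda.$$
The first lemma says that, for large $t$, sections on $X$ lift with almost no loss of average weight.

\begin{lem}\label{lem:lift}
For every $\varepsilon>0$ there is $t$ such that $\sigma_t(m)\geq(S-\varepsilon)\,m\dim R_m$ for all large $m$.
\end{lem}
\begin{proof}
Put
$$\varphi_t(\lambda)=\liminf_{m\to\infty}\frac{\dim F_t^{\lambda m}R_m}{m^n/n!}.$$
This function is non-increasing in $\lambda$ and non-decreasing in $t$. We claim that
\begin{equation}\label{eq:phi}
\sup_t\varphi_t(\lambda')\geq\vol_H(E,\lambda)\qquad\text{whenever }0\leq\lambda'<\lambda.
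\end{equation}

We may assume that $\vol_H(E,\lambda)>0$. Then there is a non-zero $g_0\in R_a$, for some $a\geq1$, with $\ord_E(g_0)\geq\lambda a$. Choose $\lambda''$ with $\lambda'<\lambda''<\lambda$, and set
$$V_m=\{g\in R_m:\ord_E(g)\geq\lambda''m\}.$$
For large $m$ the integer $j=\lceil\lambda''m/(\lambda a)\rceil$ satisfies $ja<m$, and $V_m\supset g_0^jR_{m-ja}$. So $V_m$ defines a map that is birational onto its image.

Let $\eta>0$. By Theorem \ref{thm:fujita} there is $m_0$ with
$$\lim_{j\to\infty}\frac{\dim(V_{m_0})^j}{(jm_0)^n/n!}\geq\vol_H(E,\lambda'')-\eta\geq\vol_H(E,\lambda)-\eta.$$
Take $t\geq\lambda''m_0$. By \eqref{eq:w} we have $V_{m_0}\subset F_t^{\lambda''m_0}R_{m_0}$. For large $m$ and $j=\lfloor m/m_0\rfloor$ we have $j\lambda''m_0\geq\lambda'm$, and so
$$x_0^{m-jm_0}(V_{m_0})^j\subset F_t^{\lambda'm}R_m.$$
Hence $\varphi_t(\lambda')\geq\vol_H(E,\lambda)-\eta$, which proves \eqref{eq:phi}.

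A monotone function is continuous almost everywhere. So \eqref{eq:phi} gives $\sup_t\varphi_t\geq\vol_H(E,\cdot)$ almost everywhere. Since $\dim R_m\sim d\,m^n/n!$, Fatou's lemma and monotone convergence give
\[\sup_t\,\liminf_{m\to\infty}\frac{\sigma_t(m)}{m\dim R_m}\geq\sup_t\frac1d\int_0^\infty\varphi_t(\lambda)\,d\lambda\geq S.\qedhere\]
\end{proof}

Next we find a form of large weight whose leading monomial involves all the variables equally.

\begin{lem}\label{lem:G}
For every $\varepsilon>0$ there are integers $t,a\geq1$ and a form $G$ such that
\begin{itemize}
\item[(i)] the leading monomial of $G$ is $(x_0x_1\cdots x_{n+1})^a$;
\item[(ii)] $\dfrac{w_t(G)}{a}\geq(n+1)S+\dfrac td-\varepsilon$.
\end{itemize}
\end{lem}
\begin{proof}
Put $\varepsilon'=\varepsilon/(n+2)$ and fix $t$ as in Lemma \ref{lem:lift} for $\varepsilon'$. Let $M$ be a large integer.

The function $w_t$ takes finitely many values on $P_M\setminus\{0\}$. For each monomial $\mu$ of degree $M$, choose $g_\mu$ with largest $w_t$ among the forms with leading monomial $\mu$. Let $G=\prod_\mu g_\mu$. The leading monomial of $G$ is the product of all monomials of degree $M$. By symmetry, (i) holds with
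$$a=\frac{M\dim P_M}{n+2}.$$

The dimension of a subspace of $P_M$ equals the number of leading monomials of its non-zero elements. So for each $j$, the number of $\mu$ with $w_t(g_\mu)\geq j$ is the dimension of $\{g\in P_M:w_t(g)\geq j\}$. Summing over $j\geq1$, we obtain
\begin{equation}\label{eq:best}
w_t(G)\geq\sum_\mu w_t(g_\mu)\geq\sum_{g\in\mathcal B}w_t(g)\qquad\text{for every basis }\mathcal B\text{ of }P_M.
\end{equation}

For each $m$, choose a basis of $R_m$ compatible with the filtration $F_t^\bullet$. Lift it to a set $\mathcal B_m\subset P_m$ whose $w_t$-values add up to at least $\sigma_t(m)$. The union of the sets $f^i\mathcal B_{M-id}$, for $0\leq i\leq M/d$, is a basis of $P_M$. By \eqref{eq:best} and Lemma \ref{lem:lift},
\begin{equation}\label{eq:sum}
w_t(G)\geq\frac td\sum_i id\,\dim R_{M-id}+(S-\varepsilon')\sum_i(M-id)\dim R_{M-id}-O(1)
\end{equation}
as $M\to\infty$. The error term accounts for the finitely many degrees in which the inequality of Lemma \ref{lem:lift} fails.

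We have $a\sim M^{n+2}/(n+2)!$ and
$$\sum_i(M-id)\dim R_{M-id}\sim\frac1d\int_0^M\frac{d\,y^{n+1}}{n!}\,dy=\frac{(n+1)M^{n+2}}{(n+2)!}\sim(n+1)a.$$
The two sums in \eqref{eq:sum} add up to $M\dim P_M=(n+2)a$, so the first is asymptotic to $a$. Therefore
$$\liminf_{M\to\infty}\frac{w_t(G)}a\geq\frac td+(n+1)(S-\varepsilon'),$$
and (ii) holds for large $M$.
\end{proof}

Let $q$ be a power of $p$ and let $\Phi=\Tr_{(x_0,\dots,x_{n+1})}$. For $\kappa\in k$, the map $\Phi$ sends
$$\kappa\,(x_0\cdots x_{n+1})^{q-1}x^{q\beta}\longmapsto\kappa^{1/q}x^\beta,$$
and it sends every monomial not of this shape to zero. The last lemma bounds the order along $E$ of a trace.

\begin{lem}\label{lem:descent}
Let $g$ be a form of degree $q(d-1)+(q-1)(n+2)$. Then $h=\Phi(g)$ lies in $P_{d-1}$, and for every $t\geq1$
$$\ord_E(h|_X)\geq\frac{w_t(g)}q-t-A.$$
\end{lem}
\begin{proof}
The degree of $h$ is clear from the description of $\Phi$. Since $\deg g\equiv-(n+2)$ modulo $q$, if $n+1$ of the exponents of a monomial of $g$ are congruent to $-1$, then so is the remaining one. Hence $h^\circ=\Tr_z(g^\circ)$, where $z=(z_1,\dots,z_{n+1})$.

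Let $y=(z_1,\dots,z_n,f^\circ)$. Then $dz=\Delta^{-1}dy$, and \eqref{eq:cartier} gives $h^\circ/\Delta=\Tr_y(g^\circ/\Delta)$. In other words, if we write
$$\frac{g^\circ}{\Delta}=\sum_{0\leq\alpha_1,\dots,\alpha_n,j\leq q-1}b_{\alpha,j}^q\,z_1^{\alpha_1}\cdots z_n^{\alpha_n}(f^\circ)^j,$$
then $h^\circ/\Delta=b_{(q-1,\dots,q-1),\,q-1}$.

Apply $\iota$ to this identity. As $\iota(\Delta)$ is a unit of $\calO[[s]]$, the left side becomes a series $\sum a_is^i\in\calO[[s]]$ on which $w_t$ is at least $w_t(g)$. In particular
\begin{equation}\label{eq:coefficient}
\ord_E(a_{q-1})\geq w_t(g)-(q-1)t.
\end{equation}
On the right side, each $\iota(b_{\alpha,j})^q$ is a Laurent series in $s^q$. Comparing the coefficients of $s^{q-1}$, we find
$$a_{q-1}=\sum_\alpha\beta_\alpha^q\,\bar z_1^{\alpha_1}\cdots\bar z_n^{\alpha_n},$$
where $\beta_\alpha\in k(X)$ is the constant term of $\iota(b_{\alpha,q-1})$. Therefore
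$$\Tr_{(\bar z_1,\dots,\bar z_n)}(a_{q-1})=\beta_{(q-1,\dots,q-1)}=(h^\circ/\Delta)|_X.$$
Since $\Delta|_X$ is a unit at $\xi$, the result follows from Lemma \ref{lem:trace} and \eqref{eq:coefficient}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:forms}]
Put $\theta=(n+1)S-A$. Choose $\varepsilon>0$ such that the interval $[\theta-2\varepsilon,\theta)$ contains no integer. Take $t$, $a$ and $G$ as in Lemma \ref{lem:G}. For a power $q$ of $p$ put
$$b=\Big\lfloor\frac{q-1}a\Big\rfloor,\qquad j=\Big\lfloor\frac{q(d-1)}d\Big\rfloor.$$
The leading monomial of $G^bf^j$ is $(x_0\cdots x_{n+1})^{ab}x_0^{dj}$. It divides
\begin{equation}\label{eq:monomial}
(x_0\cdots x_{n+1})^{q-1}x_0^{q(d-1)}.
\end{equation}
Multiply $G^bf^j$ by the quotient to obtain a form $g$ with leading monomial \eqref{eq:monomial}, and let $h=\Phi(g)\in P_{d-1}$.

The coefficient of $x_0^{d-1}$ in $h$ is the $q$-th root of the coefficient of \eqref{eq:monomial} in $g$. It is non-zero, so $h(u)\neq0$.

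By Lemma \ref{lem:descent},
$$\ord_E(h|_X)\geq\frac{b\,w_t(G)+jt}{q}-t-A.$$
As $q\to\infty$, the right side tends to
$$\frac{w_t(G)}a+\frac{d-1}{d}\,t-t-A=\frac{w_t(G)}a-\frac td-A\geq\theta-\varepsilon.$$
So $\ord_E(h|_X)\geq\theta-2\varepsilon$ when $q$ is large. This order is an integer, hence it is at least $\theta$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\label{sec:proof}
Let $E$ be a prime divisor over $X$, and consider the linear subspace
$$W=\{h\in P_{d-1}:\ord_E(h|_X)\geq(n+1)S_H(E)-A(E)\}.$$
By Proposition \ref{prop:forms}, the base locus of $W$ in $\bbP^{n+1}$ is contained in $X$. Corollary \ref{cor:order} then provides $h\in W$ with
$$(n+1)S_H(E)-A(E)\leq\ord_E(h|_X)\leq\frac{(d-1)\,d^{1/c}}{c}A(E).$$
Rearranging,
$$\frac{A(E)}{S_H(E)}\geq\frac{(n+1)\,c}{c+(d-1)\,d^{1/c}}.$$
Taking the infimum over $E$ proves the theorem. \qed

\section{Fano hypersurfaces}\label{sec:fano}
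In characteristic $0$, Fujita and Odaka showed that $\delta(X)>1$ implies uniform K-stability \cite{FO}. This implication needs neither resolution of singularities nor the Minimal Model Program. We include the standard argument, in the language of \cite{BHJ}, to make clear that it holds over $k$.

\begin{prop}\label{prop:criterion}
Let $X$ be a smooth Fano variety of dimension $n$ with $\delta(X)\geq1$. Every normal ample test configuration $(\calX,\calL)$ of $(X,-K_X)$ satisfies
$$\DF(\calX,\calL)\geq\frac{\delta(X)-1}{n}\,J^{\NA}(\calX,\calL).$$
\end{prop}
\begin{proof}
Put $L=-K_X$, $V=L^n$ and $\delta=\delta(X)$. Compactify $(\calX,\calL)$ trivially over $\bbP^1$. Let $\calY$ be the normalisation of the graph of the natural birational map $\calX\dashrightarrow X\times\bbP^1$, and let $\rho\colon\calY\to X$ be the projection. We also write $\calL$ for its pull-back to $\calY$. Let $F_i$ be the components of the central fibre $\calY_0$, and write
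$$\calY_0=\sum b_iF_i,\qquad\calL=\rho^*L+\sum b_i\phi_iF_i,\qquad\phi_i\in\bbQ.$$
The numbers $c_i=b_i(F_i\cdot\calL^n)/V$ are non-negative and add up to $1$. Put $E^{\NA}=\calL^{n+1}/((n+1)V)$. We use the following facts from \cite[\S\S2--4 and \S7]{BHJ}, all valid in any characteristic.
\begin{itemize}
\item[(a)] The Odaka--Wang formula: $\DF(\calX,\calL)=V^{-1}K_{\calY/\bbP^1}\cdot\calL^n+nE^{\NA}$.
\item[(b)] The restriction $v_i$ of $b_i^{-1}\ord_{F_i}$ to $k(X)$ is either trivial or a positive multiple of $\ord_E$ for a prime divisor $E$ over $X$. Extend $A$ and $S_L$ to such valuations by homogeneity, with value $0$ on the trivial valuation. Then the coefficient of $F_i$ in $K_{\calY/X\times\bbP^1}$ is $b_i(1+A(v_i))-1$.
\item[(c)] Let $\tau$ be the coordinate on $\bbA^1$. For $m$ sufficiently divisible, filter $H^0(X,mL)$ by giving $g$ weight at least $\lambda$ when $\tau^{-\lambda}\rho^*g$ is a regular section of $m\calL$ over $\bbA^1$. The average weight of a compatible basis, divided by $m$, tends to $E^{\NA}$.
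\item[(d)] The number $E^{\NA}-\sum c_i\phi_i$, which is $I^{\NA}-J^{\NA}$ in the notation of \cite{BHJ}, is at least $J^{\NA}/n$.
\end{itemize}

By (b), the coefficient of $F_i$ in $K_{\calY/X\times\bbP^1}$ is at least $b_iA(v_i)$. Since $K_{\calY/\bbP^1}=K_{\calY/X\times\bbP^1}-\rho^*L$, formula (a) gives
\begin{equation}\label{eq:DF}
\DF(\calX,\calL)=\frac{(K_{\calY/\bbP^1}+\calL)\cdot\calL^n}{V}-E^{\NA}\geq\sum c_i\big(A(v_i)+\phi_i-E^{\NA}\big).
\end{equation}

If $g\in H^0(X,mL)$ has weight $\lambda$ in (c), then regularity along $F_i$ gives $\lambda\leq v_i(g)+m\phi_i$. The sum of the values of $v_i$ on any basis of $H^0(X,mL)$ is at most
$$m\int_0^\infty\dim\{g\in H^0(X,mL):v_i(g)\geq\mu m\}\,d\mu.$$
The integrand vanishes outside a bounded interval that does not depend on $m$. Dividing by $m\,h^0(X,mL)$ and letting $m\to\infty$, we obtain $E^{\NA}\leq S_L(v_i)+\phi_i$. Hence
$$A(v_i)\geq\delta S_L(v_i)\geq\delta(E^{\NA}-\phi_i).$$
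Substituting into \eqref{eq:DF} and using (d),
\[\DF(\calX,\calL)\geq(\delta-1)\Big(E^{\NA}-\sum c_i\phi_i\Big)\geq\frac{\delta-1}{n}J^{\NA}(\calX,\calL).\qedhere\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:stable}]
We have $\delta(X)=\delta(X,H)/r$. By Theorem \ref{thm:main}, $\delta(X)>1$ as soon as
$$(n+1)c>rc+r(d-1)d^{1/c}.$$
Since $n+1-r=d-1$, this inequality says that $c>r\,d^{1/c}$, which is \eqref{eq:range}. In that case $X$ is uniformly K-stable by Proposition \ref{prop:criterion}. It remains to check \eqref{eq:range} in the three listed cases. Note that $d=n+2-r\leq2c+2-r$.

In case (i),
$$c\,d^{-1/c}=c\exp\Big(-\frac{\log d}c\Big)>c-\log d\geq r.$$

In case (ii) we have $c\geq5$, $c/r\geq3/2$ and $d\leq2c-1$. If $c\geq6$, then
$$(c/r)^c\geq(3/2)^c>2c-1\geq d.$$
If $c=5$, then $n\leq10$, so $r=3$ and $(5/3)^5>9\geq d$.

In case (iii), if $r=2$, then $c\geq4$ and $(c/2)^c\geq2^c>2c\geq d$. If $r=1$, then $c\geq3$ and $c^c>2c+1\geq d$.
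\end{proof}

\begin{thebibliography}{99}

\bibitem{AZ1} H. Abban and Z. Zhuang, \emph{K-stability of Fano varieties via admissible flags}, Forum Math. Pi \textbf{10} (2022), e15.

\bibitem{AZ2} H. Abban and Z. Zhuang, \emph{Seshadri constants and K-stability of Fano manifolds}, Duke Math. J. \textbf{172} (2023), 1109--1144.

\bibitem{BJ} H. Blum and M. Jonsson, \emph{Thresholds, valuations, and K-stability}, Adv. Math. \textbf{365} (2020), 107062.

\bibitem{BHJ} S. Boucksom, T. Hisamoto and M. Jonsson, \emph{Uniform K-stability, Duistermaat--Heckman measures and singularities of pairs}, Ann. Inst. Fourier \textbf{67} (2017), 743--841.

\bibitem{BK} M. Brion and S. Kumar, \emph{Frobenius splitting methods in geometry and representation theory}, Progr. Math. 231, Birkh\"auser, 2005.

\bibitem{CDG} L. Campo, K. DeVleming and T. Duarte Guerreiro, \emph{K-stability of complete intersections}, arXiv:2608.09293.

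\bibitem{dFEM} T. de Fernex, L. Ein and M. Musta\c{t}\u{a}, \emph{Multiplicities and log canonical threshold}, J. Algebraic Geom. \textbf{13} (2004), 603--615.

\bibitem{Fujita} K. Fujita, \emph{K-stability of Fano manifolds with not small alpha invariants}, J. Inst. Math. Jussieu \textbf{18} (2019), 519--530.

\bibitem{FO} K. Fujita and Y. Odaka, \emph{On the K-stability of Fano varieties and anticanonical divisors}, Tohoku Math. J. \textbf{70} (2018), 511--521.

\bibitem{GL} S. R. Ghorpade and G. Lachaud, \emph{\'Etale cohomology, Lefschetz theorems and number of points of singular varieties over finite fields}, Mosc. Math. J. \textbf{2} (2002), 589--631. Corrected version: arXiv:0808.2169.

\bibitem{HW} N. Hara and K.-i. Watanabe, \emph{F-regular and F-pure rings vs. log terminal and log canonical singularities}, J. Algebraic Geom. \textbf{11} (2002), 363--392.

\bibitem{HO} M. Hattori and Y. Odaka, \emph{Minimization of Arakelov K-energy for many cases}, arXiv:2211.03415.

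\bibitem{Hooley} C. Hooley, \emph{On the number of points on a complete intersection over a finite field}, with an appendix by N. M. Katz, J. Number Theory \textbf{38} (1991), 338--358.

\bibitem{LM} R. Lazarsfeld and M. Musta\c{t}\u{a}, \emph{Convex bodies associated to linear series}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{42} (2009), 783--835.

\bibitem{KLiuHXu} K. Liu and H. Xu, \emph{K\"ahler--Einstein metrics on quartic hypersurfaces}, arXiv:2611.38927.

\bibitem{Liu} Y. Liu, \emph{K-stability of cubic fourfolds}, J. Reine Angew. Math. \textbf{786} (2022), 55--77.

\bibitem{LiuXu} Y. Liu and C. Xu, \emph{K-stability of cubic threefolds}, Duke Math. J. \textbf{168} (2019), 2029--2073.

\bibitem{OS} Y. Odaka and Y. Sano, \emph{Alpha invariant and K-stability of $\bbQ$-Fano varieties}, Adv. Math. \textbf{229} (2012), 2818--2834.

\bibitem{TW} S. Takagi and K.-i. Watanabe, \emph{On F-pure thresholds}, J. Algebra \textbf{282} (2004), 278--297.

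\bibitem{XZ} C. Xu and Z. Zhuang, \emph{Open problems in K-stability of Fano varieties}, arXiv:2601.15576.

\end{thebibliography}

\end{document}
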